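\documentclass[oneside]{amsart}
\usepackage[letterpaper, total={6.5in, 8.5in}]{geometry}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A two-point problem with no regular solution]{A two-point boundary value problem of ideal hydrodynamics with no regular solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a star-shaped plane domain with analytic boundary, and a homotopy class of paths of area-preserving diffeomorphisms of it, that contains no classical Euler flow, minimising or not. Thus the $L^2$ exponential map does not cover the universal cover of the diffeomorphism group. The class contains exactly one Lagrangian solution, and its vorticity lies in weak $L^2$ but not in $L^2$. So a two-dimensional Euler flow need not be as smooth as its endpoints. For a suitable smooth metric on the disc, the endpoint can be taken to be an isometry.
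\end{abstract}

\maketitle

\section{Introduction}
An ideal fluid filling a compact surface $M$ obeys the Euler equations
\begin{equation}\label{Euler}
\begin{cases}
\partial_t u+\nabla_u u=-\nabla p,\\
\dv u=0,
\end{cases}
\end{equation}
with $u$ tangent to $\partial M$. Arnold \cite{arnold} identified the flow maps of \eqref{Euler} with the geodesics of the $L^2$ metric on the group of area-preserving diffeomorphisms. Ebin and Marsden \cite{em} showed that the Sobolev completions $\D^s_\mu(M)$, $s>2$, carry a smooth exponential map which is a local diffeomorphism at the identity $e$. Hence every configuration close enough to $e$ is reached by an Euler flow.

On a complete finite dimensional manifold, every homotopy class of paths between two points contains a geodesic. Two-dimensional fluids have much in common with that situation. Geodesics exist for all time, and on closed surfaces the exponential map is Fredholm of index zero \cite{emp}. These facts suggest solving the two-point problem in the large by degree theory or by a Hopf--Rinow argument; see \cite{shn05,mp} and the problem list of Khesin, Misio{\l}ek and Shnirelman \cite{kms}. Heslin \cite{heslin} supplied a further piece of evidence. He proved that on the flat torus a geodesic of class $H^s$, $s>6$, has all the Sobolev regularity of its endpoints. Two questions arise. \textit{Does every homotopy class of paths contain an Euler flow? Does the regularity of the endpoints pass to the flow when the flow is not assumed regular to begin with?} We answer both in the negative.

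The classical negative result is Shnirelman's \cite{shn85}: some configurations of the three-dimensional cube are not reached by a \emph{shortest} path. It does not exclude other geodesics. Drivas, Heslin and Misio{\l}ek \cite{dhm} recently showed that small normal neighbourhoods on flat tori are geodesically convex, and gave a criterion for the global existence of minimisers. We know of no published result that excludes all Euler flows from a homotopy class. Our results are the following.

\begin{theorem}\label{thm:nonexistence}
For every $s>2$ there exist a compact star-shaped domain $M$ in the Euclidean plane with real-analytic boundary, a map $\eta\in\D^s_\mu(M)$, and a homotopy class of paths from $e$ to $\eta$ in $\D^s_\mu(M)$ that contains no $L^2$ geodesic. In other words, the lift of $\exp_e$ to the universal cover of $\D^s_\mu(M)$ is not surjective.
\end{theorem}

The reason is that the problem has a unique solution in a much larger space, and this solution is singular. The \emph{Lagrangian solutions} in the next statement are defined in Section \ref{background}. They include all classical solutions and all Yudovich solutions.

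\begin{theorem}\label{thm:singular}
The class in Theorem \ref{thm:nonexistence} contains exactly one Lagrangian solution of \eqref{Euler}. It is steady, and it has a stream function $\Psi\geq0$ which vanishes at one interior point and satisfies $\Delta\Psi=\frac12\Psi^{-1/2}$ elsewhere. Its vorticity belongs to weak $L^2$ but not to $L^2$.
\end{theorem}

The map $\eta$ is analytic away from one point, where it has any prescribed finite order of smoothness. If the metric may differ from the Euclidean one by terms vanishing to infinite order at that point, the endpoint becomes as simple as possible.

\begin{theorem}\label{thm:halfturn}
There exist a smooth centrally symmetric disc $M\subset\R^2$ and a smooth metric on it, Euclidean to infinite order at the origin, for which $-e:x\mapsto-x$ is an isometry with the following property. Exactly two Lagrangian solutions go from $e$ to $-e$ while carrying the boundary through half a turn, one in each direction. They are steady and isochronal, and their vorticity is not in $L^2$.
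\end{theorem}

Heslin observed that on the torus an isochronal flow is either smooth or of low regularity. Theorem \ref{thm:halfturn} shows that on a disc the second alternative occurs. See \cite{dmsy,de} for smooth isochronal flows.

The results also bear on Parker's problem \cite{parker}, which asks whether every smooth braiding of line-tied magnetic field lines admits a smooth equilibrium. In reduced magnetohydrodynamics the equilibria in $M\times[0,\pi]$ are the solutions of \eqref{Euler}, with height as time and current as vorticity \cite{vb}. The braid is the homotopy class. Theorem \ref{thm:singular} gives a braid, as smooth as we please, with no equilibrium of bounded current, stable or unstable. Ng and Bhattacharjee \cite{nb} proposed that singular currents should be deduced from a uniqueness theorem, and Zhou, Huang, Qin and Bhattacharjee \cite{zhqb} studied their formation numerically.

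We do not prove that $\eta$ is missed by the geodesics in the \emph{other} homotopy classes. Nor do we settle the two-point problem on the flat torus or the round disc. See Remark \ref{limits}.

The uniqueness proof is a Pohozaev-type argument. Dilations were used in this way by Knops and Stuart \cite{ks} for affine boundary data in elasticity, and by Aly \cite{aly} for the trivial braid in a star-shaped cylinder. The corresponding virial identity for the Euler equations is due to Shankar \cite{shankar}, and Alazard and Said \cite{as} formulate it for fixed vector fields of constant divergence. Our final step, a one-dimensional inequality along each trajectory, follows the idea of Brenier's minimality criterion \cite{brenier}. The new ingredients are the singular solution, an anisotropic dilation transported by it, and an inequality that holds exactly at the conjugate time.

Section \ref{background} contains the definitions and a topological lemma. In Section \ref{cusp} we construct the singular flow. Theorems \ref{thm:nonexistence} and \ref{thm:singular} are proved in Section \ref{main}, and Theorem \ref{thm:halfturn} in Section \ref{smooth}.

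\section{Isotopies of the Disc and Lagrangian Solutions}\label{background}
Throughout, $M\subset\R^2$ is a compact domain bounded by a smooth Jordan curve. It has coordinates $(X,Y)$, a smooth metric $\g$ and area form $\mu$. After rescaling time we take all paths to be defined on $[0,\pi]$. A continuous divergence-free field $u$ tangent to $\partial M$ has a stream function $\psi\in C^1(M)$, normalised by
\[
\iota_u\mu=-d\psi,\qquad \psi|_{\partial M}=0 .
\]
Its vorticity is $\omega=\rot u=\Delta\psi$.

\subsection{Lagrangian Solutions}
An \emph{isotopy} is a continuous family $\gamma_t$ of area-preserving homeomorphisms of $M$ with $\gamma_0=e$ and $\partial_t\gamma_t=u(t)\circ\gamma_t$. Here $u$ is required to be continuous on $[0,\pi]\times M$, divergence-free and tangent to $\partial M$.

\begin{definition}
An isotopy is a \emph{Lagrangian solution} of \eqref{Euler} if $u\in L^\infty(0,\pi;W^{1,p}(M))$ for some $p>1$, and $\omega(t)\circ\gamma_t=\omega(0)$ for all $t$.
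\end{definition}

Geodesics in $\D^s_\mu(M)$, $s>2$, are Lagrangian solutions. So are the flows with bounded vorticity of Yudovich \cite{yudovich}.

\subsection{Homotopy Classes}
We say that two paths of homeomorphisms from $e$ to the same endpoint are \emph{in the same class} if the two trajectories of a boundary point are homotopic in $\partial M$ with fixed ends. Homotopic paths in $\D^s_\mu(M)$ are in the same class.

The following invariance is classical for smooth isotopies. We derive it from winding numbers, as in the Fathi and Gambaudo--Ghys description of the Calabi invariant \cite{gg}, so that no derivative of $\gamma_t$ is needed.

\begin{lemma}\label{action}
Let $\lambda$ be a continuous one-form on $M$ with $d\lambda=4\mu$ in the sense of distributions. For every $x\in M$, the number
\[
\int_0^\pi\big(\lambda(u)-4\psi\big)(t,\gamma_t(x))\,dt
\]
depends only on $\gamma_\pi$ and on the class of the isotopy $\gamma$.
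\end{lemma}

\begin{proof}
For $x\neq y$, let $\Theta(x,y)$ be the total change of $\arg(\gamma_t(x)-\gamma_t(y))$ over $[0,\pi]$. For two isotopies with the same endpoint, the difference of the functions $\Theta$ is continuous and takes values in $2\pi\Z$. The set of pairs of distinct points is connected, so this difference is constant. If the isotopies are in the same class, the constant is zero. Indeed, a loop of pairs of distinct points of $\partial M$ is contractible as soon as the loop of first points is.

Define the continuous one-form $\alpha(z)=\int_M d_z\arg(z-z')\,\mu(z')$. It satisfies $d\alpha=2\pi\mu$ in $M$. By Stokes' theorem on the complement of a small disc about $z$,
\[
\int_M d_{z'}\arg(z-z')\big(u(z')\big)\,\mu(z')=\int_M d\psi\wedge d_{z'}\arg(z-z')=-2\pi\psi(z).
\]
The kernel is $O(|z-z'|^{-1})$ and $\gamma_t$ preserves $\mu$, so Fubini's theorem gives
\[
\int_M\Theta(x,y)\,\mu(y)=\int_0^\pi\big(\alpha(u)-2\pi\psi\big)(t,\gamma_t(x))\,dt .
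\]
Finally $\lambda-\frac2\pi\alpha=df$ for some $f\in C^1(M)$, and $df$ contributes $f(\gamma_\pi(x))-f(x)$.
\end{proof}

\section{Cusp Flows}\label{cusp}
We use auxiliary polar coordinates $(r,\theta)\in[0,r_0]\times\R/2\pi\Z$, and we shrink $r_0$ whenever convenient. The symbol $O(r^n)$ denotes $r^n$ times a \emph{smooth} function of $(r,\theta)$, and of $t\in[0,\pi]$ when time is present. Consider a smooth map $\Phi(r,\theta)=(X,Y)$ with $\Phi(r,\theta+\pi)=-\Phi(r,\theta)$ and
\begin{equation}\label{Phi}
X=r\cos\theta+O(r^5),\qquad Y=r^3\big(\cos^2\theta\sin\theta+\tfrac13\sin^3\theta\big)+O(r^7).
\end{equation}

\begin{lemma}\label{coordinates}
The map $\Phi$ induces a homeomorphism of the disc $\{r\leq r_0\}$ onto a neighbourhood of the origin, and it is a diffeomorphism for $r>0$. The operators $\partial_X$ and $\partial_Y$ map $O(r^n)$ to $O(r^{n-1})$ and to $O(r^{n-3})$ respectively. For small $\rho>0$ the domain $M_\rho=\Phi(\{r\leq\rho\})$ is star-shaped.
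\end{lemma}

\begin{proof}
The leading part $\Phi^0$ of \eqref{Phi} is the map $(X,v)\mapsto(X,X^2v+\frac13v^3)$, written in the polar coordinates of $(X,v)$. It is a homeomorphism of the plane and a diffeomorphism off the origin. With $\delta_r(X,Y)=(rX,r^3Y)$ we have $\Phi(r,\theta)=\delta_r\big(\Phi^0(1,\theta)+O(r^4)\big)$. Hence $(\Phi^0)^{-1}\circ\Phi$ has the form $(r+O(r^5),\theta+O(r^4))$, which proves the first claim. The second follows from
\[
\partial_X=\frac{Y_\theta\partial_r-Y_r\partial_\theta}{X_rY_\theta-X_\theta Y_r},\qquad
\partial_Y=\frac{X_r\partial_\theta-X_\theta\partial_r}{X_rY_\theta-X_\theta Y_r},\qquad
X_rY_\theta-X_\theta Y_r=r^3+O(r^7).
\]
The third follows from $XY_\theta-YX_\theta=r^4(\cos^4\theta+\frac13\sin^4\theta)+O(r^8)>0$.
\end{proof}

To leading order $M_\rho$ is the thin dumbbell $|Y|\leq\frac13(\rho^2+2X^2)\sqrt{\rho^2-X^2}$. From now on we regard $r$ and $\theta$ as functions on the physical plane.

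\begin{definition}\label{def:cusp}
Let $\g$ be a smooth metric near the origin which is Euclidean to infinite order there, and let $N\geq4$. A \emph{cusp flow of order $N$} is a vector field $\bar u=\nu(r)\partial_\theta$, written in coordinates satisfying \eqref{Phi}, such that
\[
\mu=r^3\,dr\wedge d\theta,\qquad \nu=1+O(r^N),\qquad \rot\bar u=\bar\omega(r)=r^{-2}+O(r^2).
\]
\end{definition}

By Lemma \ref{coordinates}, $\bar u$ is continuous and $\nabla\bar u=O(r^{-2})$, so $\bar u\in W^{1,p}$ for all $p<2$. Its flow $\bar\gamma_t:(r,\theta)\mapsto(r,\theta+t\nu(r))$ preserves $\bar\omega$. It is therefore a Lagrangian solution in every $M_\rho$. Its stream function $\bar\psi$ satisfies $\bar\psi'(r)=r^3\nu$, and \eqref{Euler} holds with the continuous pressure $\int\bar\omega\,d\bar\psi-\frac12|\bar u|^2$. The set $\{\bar\omega>L\}$ has area asymptotic to $\frac\pi2L^{-2}$. Thus $\bar\omega$ is in weak $L^2$ and not in $L^2$.

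\begin{proposition}\label{existence}
For every $N\geq4$ the Euclidean metric has a cusp flow of order $N$, with $\Phi$ analytic in $(r,\theta)$. Its stream function $\Psi=\bar\psi-\bar\psi(0)$ satisfies $\Delta\Psi=\frac12\Psi^{-1/2}$ off the origin.
\end{proposition}

\begin{proof}
The proof has three steps. We solve the equation with $v=\Psi_Y$ as an independent variable, we introduce action-angle coordinates, and we then flatten the period function. We write $O_n$ for an analytic function of $(X,v)$ vanishing to order at least $n$ at the origin.

\emph{Step 1.} Let $g(X)=\frac12X^2+\sum_{j=3}^Jg_jX^{2j}$. By the Cauchy--Kovalevskaya theorem, the system
\begin{equation}\label{CK}
E_v=vD,\qquad Y_v=2ED,\qquad q_v=Y_X,\qquad\text{where}\quad D=\frac{1+Y_X^2}{1+2Eq_X},
\end{equation}
with data $(E,Y,q)=(g,0,-2gg')$ on $v=0$, has a unique analytic solution near the origin. By uniqueness, $E$ is even in both variables, while $Y$ is even in $X$ and odd in $v$. Integrating \eqref{CK} gives in turn $E=O_2$, $Y=O_3$, $q=O_3$, and then
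\begin{equation}\label{expansions}
D=1+O_4,\qquad E=\tfrac12(X^2+v^2)+O_6,\qquad Y=X^2v+\tfrac13v^3+O_7 .
\end{equation}
Since $Y_v>0$ off the origin, $(X,v)\mapsto(X,Y)$ is a homeomorphism near the origin and a diffeomorphism off it.

Define $\Psi(X,Y)=E^2$. We claim that $d\Psi=v\,dY-q\,dX$. The $dv$-components agree because $2EE_v=vY_v$. The difference of the $dX$-components is $2EE_X-vY_X+q$. It vanishes on $v=0$, and its $v$-derivative vanishes by \eqref{CK}. Hence $\Psi_Y=v$ and $\Psi_X=-q$. Changing variables,
\[
\Delta\Psi=\frac1{Y_v}-q_X+\frac{q_vY_X}{Y_v}=\frac{1+Y_X^2}{2ED}-q_X=\frac1{2E}=\frac12\Psi^{-1/2}.
\]

\emph{Step 2.} We have $\mu=2ED\,dX\wedge dv$. So in the variables $(X,v)$ the velocity is the analytic field
\begin{equation}\label{field}
\bar u=D^{-1}\big(-E_v\,\partial_X+E_X\,\partial_v\big)=-v\,\partial_X+X\,\partial_v+O_5 .
\end{equation}
Put $(X,v)=\ell(\cos\varphi,\sin\varphi)$ and $\sigma=\sqrt{2E}=\ell+O(\ell^5)$. Then $(\sigma,\varphi)$ is an analytic reparametrisation of $(\ell,\varphi)$. The function $\sigma$ is constant on orbits, and $\dot\varphi=1+O(\sigma^4)$ is analytic in $(\sigma,\varphi)$. The period
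\[
T(\sigma)=\int_0^{2\pi}\frac{d\varphi}{\dot\varphi}=2\pi+O(\sigma^4)
\]
is analytic. It is even, because $(\sigma,\varphi)$ and $(-\sigma,\varphi+\pi)$ represent the same point. Set
\[
r^4=\frac2\pi\int_0^\sigma T(\tau)\tau^3\,d\tau,\qquad
\nu=\frac{2\pi}{T},\qquad \theta=\nu\int_0^\varphi\frac{d\varphi'}{\dot\varphi}.
\]
Then $r=\sigma+O(\sigma^5)$, $\theta=\varphi+O(\sigma^4)$ and $\bar u=\nu\partial_\theta$, and \eqref{expansions} yields \eqref{Phi}. The map $-e$ commutes with the flow and acts on each closed orbit as an involution without fixed points. It is therefore the shift of $\theta$ by $\pi$.

Since $\Psi=\sigma^4/4$ and the derivative of the enclosed area with respect to $\Psi$ is the period, the orbit with label $r$ encloses area $\pi r^4/2$. As $\mu$ is invariant under $\partial_\theta$, this gives $\mu=r^3dr\wedge d\theta$. Finally $\bar\omega=\sigma^{-2}=r^{-2}+O(r^2)$.

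\emph{Step 3.} Replace $g$ by $g+cX^{2j}$ with $j\geq3$, and mark the new solution by tildes. Let $n$ be the order of vanishing of $\tilde D-D$, and let $l=\min(2j,n+2)$. By \eqref{CK},
\[
\tilde E-E=cX^{2j}+O_{n+2},\qquad \tilde Y-Y=O_{l+1},\qquad \tilde q-q=O_{l+1}.
\]
The formula for $D$ then gives $n\geq l+2$, that is, $n\geq2j+2$. So the field \eqref{field} changes by $2jcX^{2j-1}\partial_v+O_{2j+3}$, and $\ell(\sigma,\varphi)$ changes by $O(\sigma^{2j-1})$. Consequently
\begin{equation}\label{tuning}
\tilde T-T=-2jc\,\sigma^{2j-2}\int_0^{2\pi}\cos^{2j}\varphi\,d\varphi+O(\sigma^{2j+2}),\qquad
\tilde\Phi-\Phi=O(r^{2j-1}).
\end{equation}
Choosing $g_3,\dots,g_J$ one after another, we obtain $T=2\pi+O(\sigma^{2J})$. It remains to take $2J\geq N$.
\end{proof}

\section{Main Results}\label{main}
The theorems of the introduction rest on the following uniqueness statement.

\begin{theorem}\label{uniqueness}
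Let $\bar u$ be a cusp flow, let $\rho>0$ be sufficiently small, and let $M=M_\rho$. If a Lagrangian solution $\gamma$ satisfies $\gamma_\pi=\bar\gamma_\pi$ and is in the same class as $\bar\gamma$, then $\gamma=\bar\gamma$.
\end{theorem}

Fix such a $\gamma$, with velocity $u$, stream function $\psi$ and vorticity $\omega$. Put
\[
w=u-\bar u,\qquad \phi=\psi-\bar\psi .
\]
We make no assumption on the size of $w$.

\subsection{A Virial Identity}
Introduce the time-dependent functions
\[
\vartheta=\theta-t(\nu(r)-1),\qquad a=r\cos\vartheta,\qquad b=r\sin\vartheta .
\]
In the coordinates $(a,b)$ the flow $\bar\gamma$ is the rotation with unit angular speed. The dilation $r\partial_r$, transported by $\bar\gamma$, is
\[
Z=r\partial_r+t\,r\nu'(r)\,\partial_\theta,\qquad \lambda_t:=\iota_Z\mu=r^4\,d\vartheta .
\]
We have $d\lambda_t=4\mu$, so $\dv Z=4$, and $Z$ points outwards on $\partial M$. By \eqref{Phi} its components are $X+O(r^5)$ and $3Y+O(r^7)$. Lemma \ref{coordinates} gives
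\begin{equation}\label{DZ}
DZ=\begin{pmatrix}1+O(r^4)&O(r^2)\\ O(r^6)&3+O(r^4)\end{pmatrix}.
\end{equation}
In particular $Z$ is Lipschitz, although $\bar u$ is not. Define
\[
Q(w)=2|w|^2+\ip{\nabla_wZ,w},\qquad
\beta(r)=\int_0^r\big(\tau\bar\omega'(\tau)+8\bar\omega(\tau)\big)\tau^3\,d\tau=3r^2+O(r^6).
\]

\begin{lemma}\label{virial}
We have
\begin{equation}\label{virialineq}
\int_0^\pi\!\!\int_M\Big(Q(w)+\big(\beta(r)-r^4\big)\,d\vartheta(w)\Big)\,\mu\,dt\leq0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h=\lambda_t(w)-4\phi=Z\phi-4\phi$. We first show that
\begin{equation}\label{H}
\int_0^\pi h(t,\gamma_t(x))\,dt=0\qquad\text{for every }x\in M.
\end{equation}
The function $\kappa=\lambda_0(\bar u)-4\bar\psi=r^4\nu-4\bar\psi$ is $C^1$ and depends only on $r$, with $\kappa'=r^4\nu'$. So $\lambda_t=\lambda_0-t\,d\kappa$ and $d\kappa(\bar u)=0$. Therefore
\[
h(t,\gamma_t(x))=\big(\lambda_0(u)-4\psi\big)(t,\gamma_t(x))-\frac d{dt}\big(t\,\kappa(\gamma_t(x))\big).
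\]
By Lemma \ref{action}, the first term has the same integral as it has for $\bar\gamma$, namely $\pi\kappa(x)$. The derivative integrates to $\pi\kappa(\bar\gamma_\pi(x))=\pi\kappa(x)$. This proves \eqref{H}.

Integrate \eqref{H} against $\mu$ and against $\omega(0)\mu$. Area and vorticity are both transported by $\gamma$, so
\begin{equation}\label{two}
\int_0^\pi\!\!\int_M h\,\mu\,dt=0,\qquad \int_0^\pi\!\!\int_M\omega h\,\mu\,dt=0 .
\end{equation}
This is the only place where the Euler equations for $u$ are used.

Since $\int_MZ\phi\,\mu=-4\int_M\phi\,\mu$, we have $\int_Mh\,\mu=2\int_M\lambda_t(w)\,\mu$. The first identity in \eqref{two} thus reads
\begin{equation}\label{calabi}
\int_0^\pi\!\!\int_Mr^4\,d\vartheta(w)\,\mu\,dt=0 .
\end{equation}
In the second identity write $\omega=\Delta\phi+\bar\omega$. For almost every $t$ we have $\phi\in C^1\cap W^{2,p}$ for some $p>1$. We may therefore apply the divergence theorem to $(Z\phi)\nabla\phi-\frac12|\nabla\phi|^2Z$. With $\mathbf n$ the outer normal, this gives
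\[
\int_M\Delta\phi\,(Z\phi-4\phi)\,\mu=\int_M\Big(6|\nabla\phi|^2-\ip{\nabla_{\nabla\phi}Z,\nabla\phi}\Big)\mu+\frac12\int_{\partial M}\ip{Z,\mathbf n}|\nabla\phi|^2\geq\int_MQ(w)\,\mu .
\]
Here we used that $w$ is $\nabla\phi$ turned through a right angle, so that $\ip{\nabla_{\nabla\phi}Z,\nabla\phi}+\ip{\nabla_wZ,w}=4|w|^2$. Next,
\[
\int_M\bar\omega\,(Z\phi-4\phi)\,\mu=-\int_M(r\bar\omega'+8\bar\omega)\,\phi\,\mu
=-\int_M\phi\,d(\beta\,d\vartheta)=\int_M\beta\,d\vartheta(w)\,\mu .
\]
These integrations by parts are justified by removing $\{r<\varepsilon\}$, which produces boundary terms of size $\varepsilon^2$. Adding the last two displays, and using \eqref{two} and \eqref{calabi}, we obtain \eqref{virialineq}.
\end{proof}

Write $w=w_1\partial_X+w_2\partial_Y$. By \eqref{DZ}, and because $\g$ is Euclidean to infinite order at the origin, $Q(w)$ differs from $3w_1^2+5w_2^2$ by at most $C(r^4|w|^2+r^2|w_1w_2|)$. Also $a=X+O(r^5)$, so Lemma \ref{coordinates} gives $da(w)=(1+O(r^4))w_1+O(r^2)w_2$. We estimate the cross terms by $r^2|w_1w_2|\leq\varepsilon w_2^2+r^4w_1^2/(4\varepsilon)$. This yields a constant $C_0$, independent of $\rho$, such that for small $\rho$
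\begin{equation}\label{Qbound}
Q(w)\geq(3-C_0r^4)\,da(w)^2+4w_2^2\qquad\text{on }M_\rho\setminus\{0\}.
\end{equation}

\subsection{An Inequality for Antiperiodic Curves}
The leading part of \eqref{virialineq} is Wirtinger's functional at its critical length, so it has no positivity to spare. The term $-r^4d\vartheta(w)$, which \eqref{calabi} allowed us to insert, is what absorbs the errors.

\begin{lemma}\label{wirtinger}
If $\rho$ is sufficiently small, then every $C^1$ curve $(a,b)=r(\cos\vartheta,\sin\vartheta)$ on $[0,\pi]$ with $0<r\leq\rho$ and $(a,b)(\pi)=-(a,b)(0)$ satisfies
\[
\mathcal J:=\int_0^\pi\Big((3-C_0r^4)(\dot a+b)^2+\big(\beta(r)-r^4\big)(\dot\vartheta-1)\Big)dt\geq0 .
\]
\end{lemma}

\begin{proof}
Write $\beta-r^4=3r^2-B(r)$, and put $m=B'(r)/r=4r^2+O(r^4)$. For small $\rho$ we have $r^2\leq m\leq5r^2$ whenever $r\leq2\rho$. Regard $B$ and $m$ as $C^1$ functions of $(a,b)$, and let $P(a,b)=\int_0^bm(a,\tau)\,d\tau$.

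The one-form $B\,d\vartheta+P\,da$ is closed and is invariant under $(a,b)\mapsto-(a,b)$. It is thus the differential of an even function, and its integral along an antiperiodic curve vanishes. Hence
\[
-\int_0^\pi B\,(\dot\vartheta-1)\,dt=K(a,b):=\int_0^\pi\big(P(a,b)\,\dot a+B(a,b)\big)\,dt .
\]
Moreover $\int r^2\dot\vartheta=\int(a\dot b-b\dot a)=-2\int b\dot a$. Therefore
\begin{equation}\label{Jsplit}
\mathcal J=3\int_0^\pi(\dot a^2-a^2)\,dt+K(a,b)-C_0\int_0^\pi r^4(\dot a+b)^2\,dt .
\end{equation}

Let $a_0(t)=\frac2\pi\int_0^\pi a(\tau)\cos(t-\tau)\,d\tau$ be the first harmonic of $a$. Set $b_0=-\dot a_0$ and $y=a-a_0$. Then $|a_0|,|b_0|\leq4\rho/\pi$, so every point at which $m$ is evaluated below has $r\leq2\rho$. The Fourier series of $y$ contains only odd frequencies of modulus at least $3$. So
\begin{equation}\label{gap}
\int_0^\pi(\dot a^2-a^2)\,dt=\int_0^\pi(\dot y^2-y^2)\,dt\geq\frac89\int_0^\pi\dot y^2\,dt .
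\end{equation}

We bound $K$ from below in two stages. The curve $(a_0,b_0)$ is a rotation with unit speed, so $K(a_0,b_0)=0$. Put $a_\varepsilon=a_0+\varepsilon y$. We have $\partial_aB=ma$, $\partial_bP=m$ and $\dot b_0=a_0$. Integrating by parts, with no boundary term because $P$ and $y$ are both antiperiodic, we get
\[
\frac d{d\varepsilon}K(a_\varepsilon,b_0)=\int_0^\pi m(a_\varepsilon,b_0)\,(a_\varepsilon-\dot b_0)\,y\,dt=\varepsilon\int_0^\pi m(a_\varepsilon,b_0)\,y^2\,dt\geq0
\]
for $0\leq\varepsilon\leq1$. Hence $K(a,b_0)\geq0$.

Next, since $\partial_bB=mb$ and $\dot a=\dot y-b_0$,
\[
K(a,b)-K(a,b_0)=\int_0^\pi\!\!\int_{b_0}^bm(a,\tau)\,(\tau-b_0+\dot y)\,d\tau\,dt .
\]
Split the inner integral into two parts. From $m(a,\tau)\geq a^2+\tau^2$ we obtain
\[
\frac12\int_{b_0}^bm\,(\tau-b_0)\,d\tau\geq\frac{(b-b_0)^2}2\Big(\frac{a^2}2+\frac{b_0^2+2b_0b+3b^2}{12}\Big)\geq\frac1{12}\,r^2(b-b_0)^2 .
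\]
The other part is $\int_{b_0}^bm\,\big(\frac12(\tau-b_0)+\dot y\big)\,d\tau$. Only values of $\tau$ between $b_0$ and $b_0-2\dot y$ can contribute negatively to it. As $m\leq20\rho^2$, it is at least $-20\rho^2\dot y^2$.

Finally $\dot a+b=\dot y+(b-b_0)$, so $r^4(\dot a+b)^2\leq2\rho^4\dot y^2+2\rho^2r^2(b-b_0)^2$. Inserting these bounds and \eqref{gap} into \eqref{Jsplit} gives
\[
\mathcal J\geq\Big(\frac83-20\rho^2-2C_0\rho^4\Big)\int_0^\pi\dot y^2\,dt+\Big(\frac1{12}-2C_0\rho^2\Big)\int_0^\pi r^2(b-b_0)^2\,dt .
\]
This is nonnegative for small $\rho$.
\end{proof}

\subsection{Uniqueness and Nonexistence}

\begin{proof}[Proof of Theorem \ref{uniqueness}]
Almost every trajectory of $\gamma$ avoids the origin. Indeed, $u$ is bounded, so a trajectory through the origin spends a time at least $c\varepsilon$ in the ball of radius $\varepsilon$. By incompressibility such trajectories have measure at most $C\varepsilon$, for every small $\varepsilon$.

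Along a trajectory that avoids the origin, $(a,b)$ is a $C^1$ curve with
\[
\dot a+b=da(w),\qquad \dot\vartheta-1=d\vartheta(w).
\]
Since $\gamma_\pi=\bar\gamma_\pi$, this curve is antiperiodic. Let $\mathcal J(x)$ be the quantity of Lemma \ref{wirtinger} for the trajectory of $x$.

The integrand in \eqref{virialineq} is bounded by $C/r$, so it is integrable. Insert \eqref{Qbound} into \eqref{virialineq} and change variables by $\gamma_t$. We find
\[
\int_M\mathcal J\,\mu+4\int_0^\pi\!\!\int_Mw_2^2\,\mu\,dt\leq0 .
\]
By Lemma \ref{wirtinger}, $w_2=0$. Then $\partial_X\phi=0$, and $\phi=0$ because $\phi$ vanishes on $\partial M$. So $u=\bar u$. This field is smooth off the origin, so the two flows agree on the dense set of trajectories avoiding the origin. By continuity $\gamma=\bar\gamma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:nonexistence} and \ref{thm:singular}]
Fix an integer $k\geq s$. Take the Euclidean cusp flow of Proposition \ref{existence} with $N>3k$, and let $M=M_\rho$ with $\rho$ small. This domain is star-shaped by Lemma \ref{coordinates}, and its boundary is analytic. Put $\eta=\bar\gamma_\pi$.

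For $\tau\in[-1,1]$ consider the area-preserving map
\[
\zeta_\tau:(r,\theta)\mapsto\big(r,\theta+\tau\pi(\nu(r)-1)\big).
\]
Then $\eta=-\zeta_1$, $\zeta_\tau^{-1}=\zeta_{-\tau}$, and $\zeta_\tau-e=O(r^{N+1})$. By Lemma \ref{coordinates}, all derivatives of $\zeta_\tau-e$ in $(X,Y)$ of order at most $k$ tend to zero at the origin, uniformly in $\tau$. So $\zeta_\tau$ is a continuous path of $C^k$ diffeomorphisms. In particular $\eta\in\D^s_\mu(M)$, and $\eta$ is joined to $-e$ in this group.

By the theorems of Smale \cite{smale} and Dacorogna--Moser \cite{dm}, $M$ is area-preservingly diffeomorphic to a round disc, and its group of smooth area-preserving diffeomorphisms is connected. Hence there is a path from $e$ to $\eta$ in $\D^s_\mu(M)$. After adding a suitable number of rotation loops, it is in the same class as $\bar\gamma$.

By Theorem \ref{uniqueness}, the only Lagrangian solution in this class is $\bar\gamma$. Its vorticity is in weak $L^2$ and not in $L^2$, which proves Theorem \ref{thm:singular}. A geodesic in $\D^s_\mu(M)$ is a Lagrangian solution with bounded vorticity, so the class contains none. This proves Theorem \ref{thm:nonexistence}.
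\end{proof}

\begin{remark}\label{limits}
The antiperiodic Wirtinger inequality \eqref{gap} is sharp for half a turn and false for longer rotations. For this reason the method says nothing about classes in which the boundary makes further turns, and we do not know whether those classes contain smooth geodesics. The method also needs a vector field of constant positive divergence, which does not exist on a closed surface.
\end{remark}

\section{The Smooth Setting}\label{smooth}
We do not claim that the series $\sum g_jX^{2j}$ produced in Proposition \ref{existence} converges. We sum the construction by Borel's lemma instead, and absorb the error into the metric. We write $O(r^\infty)$ for a smooth function of $(r,\theta)$ that is $O(r^n)$ for every $n$.

\begin{proposition}\label{isochronal}
There is a smooth metric $\g$ near the origin, invariant under $-e$ and Euclidean to infinite order at the origin, which has a cusp flow with $\nu\equiv1$ and $\bar\omega=r^{-2}$.
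\end{proposition}

\begin{proof}
Let $\Phi_J$ be the map obtained in Proposition \ref{existence} after choosing $g_3,\dots,g_J$. For it, $\nu=1+O(r^{2J})$ and $r^2\bar\omega=1+O(r^{2J})$. By \eqref{tuning}, $\Phi_{J+1}-\Phi_J=O(r^{2J+1})$. Borel's lemma gives a smooth $\Phi$ with $\Phi-\Phi_J=O(r^{2J+1})$ for every $J$. Passing to its odd part under $\theta\mapsto\theta+\pi$, we may assume $\Phi(r,\theta+\pi)=-\Phi(r,\theta)$. Then $\Phi$ satisfies \eqref{Phi}.

Let $G$ be the pullback of the Euclidean metric by $\Phi$. The identities for the area form and the vorticity of $\Phi_J$, for all $J$, give
\[
\det G=r^6+O(r^\infty),\qquad \partial_rG_{\theta\theta}-\partial_\theta G_{r\theta}=r+O(r^\infty).
\]
For $r>0$ define a new symmetric tensor by
\[
\tilde G_{r\theta}=G_{r\theta},\qquad
\tilde G_{\theta\theta}=\frac{r^2}2+\int_0^r\partial_\theta G_{r\theta}\,dr,\qquad
\tilde G_{rr}=\frac{r^6+G_{r\theta}^2}{\tilde G_{\theta\theta}} .
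\]
Then $\tilde G_{\theta\theta}-G_{\theta\theta}=O(r^\infty)$. Since $G_{\theta\theta}\geq\det G/G_{rr}\geq cr^6$, the derivatives of $1/\tilde G_{\theta\theta}$ grow at most like powers of $1/r$. Therefore
\[
\tilde G_{rr}-G_{rr}=\frac{r^6-\det G-G_{rr}(\tilde G_{\theta\theta}-G_{\theta\theta})}{\tilde G_{\theta\theta}}=O(r^\infty).
\]
By Lemma \ref{coordinates}, $\g=\Phi_*\tilde G$ extends smoothly across the origin and is Euclidean to infinite order there. It is invariant under $-e$. By construction its area form is $r^3dr\wedge d\theta$, and $d\big(\tilde G(\partial_\theta,\cdot)\big)=r\,dr\wedge d\theta$. So $\rot\partial_\theta=r^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:halfturn}]
Take the metric of Proposition \ref{isochronal} and $M=M_\rho$ with $\rho$ small. The flows of $\pm\bar u=\pm\partial_\theta$ are $2\pi$-periodic, equal $-e$ at time $\pi$, and have vorticity $\pm r^{-2}\notin L^2$.

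By Theorem \ref{uniqueness}, the flow of $\bar u$ is the only Lagrangian solution ending at $-e$ that turns the boundary counterclockwise through half a turn. If $\gamma$ turns it clockwise through half a turn, then $\gamma_{\pi-t}\circ\gamma_\pi^{-1}$ is a Lagrangian solution of the previous kind. Hence $\gamma$ is the flow of $-\bar u$.
\end{proof}

\end{document}
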